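# Semiparametric Efficiency under Local Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under local differential privacy, every subject randomizes his or her datum before releasing it. The best attainable asymptotic variance is known for a scalar parameter in a parametric model, and for a few special problems under restrictions on the protocol. We derive the efficiency bound for vector parameters in semiparametric models, at every privacy level. It is the least variance of a private statistic whose conditional mean is a gradient of the parameter, and it has a dual expression through a norm on scores. No protocol improves on it, even if subjects can be queried repeatedly. To attain it, we treat the optimal channel as the distribution-based target of a response-adaptive design. Two rounds suffice for bounded linear functionals in the nonparametric model, uniformly over all distributions, and for identifiable regular parametric models of any dimension. Other functionals are covered under a condition on a pilot estimator, which we verify for smooth estimating equations. One round is not enough in general. We also obtain exact minimax constants, over all interactive protocols, for mean estimation in a Euclidean ball and for discrete distributions.

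## 1. Introduction

Local differential privacy (LDP) is a model of data collection in which each subject passes a datum through a random channel and the analyst sees only the outputs. It originates with randomized response [22]. The analyst chooses the channels, possibly after inspecting earlier outputs, so private estimation is a problem of sequential design. Minimax rates are known in many models [7, 19], also for protocols that query a subject more than once [4, 8]. Such fully interactive protocols are strictly more powerful for some tasks [13].

Rates do not say which of two root-$n$ procedures needs fewer subjects. Without privacy, this is answered by the semiparametric efficiency bound [6]. Duchi and Ruan [9] showed that under LDP the local minimax risk is governed by total variation rather than by Fisher information, and they determined it up to constant factors in parametric and nonparametric problems. Exact constants are rarer. Steinberger [20] proved convolution and minimax theorems for sequentially interactive protocols in parametric models. For a one-dimensional model he identified the optimal variance and attained it in two steps; the optimal channels are studied further in [1, 15]. Ye and Barg [23] found the minimax constant for discrete distributions among non-interactive protocols. Asi, Feldman and Talwar [2] found the optimal protocol for Euclidean means among those that are non-interactive and unbiased. To our knowledge, the exact bound has remained open for general vector parameters, for infinite-dimensional nuisance parameters, and under full interaction.

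This paper treats the three cases together. Section 3 defines the bound, gives its dual form, and proves that it holds for all protocols. Section 4 introduces a nonparametric adaptive private design (NP-APD), and Section 5 shows that it attains the bound. Section 6 covers parametric models of any dimension. Section 7 proves that adaptation cannot be dispensed with, and Section 8 discusses the limits of the results. Proofs are in the Appendix.

The construction rests on an idea of Baldi Antognini, Frieri and Zagoraiou [3], developed for clinical trials without privacy. They regard the optimal design as a functional of the unknown distributions rather than of a model parameter. They estimate this target nonparametrically and keep its estimation separate from its implementation. Here channels take the place of treatments. Two new difficulties arise: the empirical distribution is not observed, and the bound must be optimized over an infinite-dimensional set of designs. Several other ingredients are borrowed. Two-step selection of a measurement appears in [12, 20]. The additivity of Fisher information in interactive protocols, combined with the van Trees inequality [11], appears in [4]. For a fixed channel, the role of conditional means of the output is classical [21]. Our duality is in the spirit of Elfving's theorem [10].

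## 2. Setup and notation

Let $X_1,\dots,X_n$ be i.i.d. with law $P\in\mathcal P$ on a standard Borel space $\mathcal X$, and let $\theta:\mathcal P\to\mathbb R^d$ be the parameter. Fix $\varepsilon>0$ and put
$$\kappa=e^\varepsilon,\qquad c_\varepsilon=\frac{\kappa+1}{\kappa-1}.$$
We write $Pf=\int f\,dP$, $\|\cdot\|$ for the Euclidean norm, $\|\psi\|_\infty=\sup_x\|\psi(x)\|$, and $\|\nu\|_1$ for the total variation of a signed or vector measure. The space of integrable functions with $P$-mean zero is $L^1_0(P)$.

A *channel* is a Markov kernel $Q$ from $\mathcal X$ to a standard Borel space such that $Q(A\mid x)\le\kappa\,Q(A\mid x')$ for all $A,x,x'$. Mixtures of channels and post-processed channels are channels. Every channel has a jointly measurable density with $q(z,x)\le\kappa q(z,x')$ for all $z,x,x'$. To obtain it, fix $x_0$ and take the limit superior of $Q(A\mid x)/Q(A\mid x_0)$ over the cells $A\ni z$ of refining finite partitions that generate the σ-field. We often use the following fact. If $u\ge0$ is finite and $u(x)\le\kappa u(x')$ for all $x,x'$, then
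$$\Big\|\int u\,d\nu\Big\|\le\kappa\,\|\nu\|_1\,Pu\qquad\text{for every }\nu\text{ and every law }P. \tag{1}$$

A *protocol* produces a transcript whose conditional density given the data, with respect to some measure $\lambda$, has the form
$$\prod_{i=1}^n q_i(z,x_i),\qquad\text{with } q_i(z,x)\le\kappa\,q_i(z,x')\ \text{ for all } i,z,x,x'. \tag{2}$$
This includes sequentially interactive protocols, in which the channel of subject $i$ depends on earlier outputs. It also includes fully interactive protocols with discrete messages, in which subjects speak repeatedly and the whole transcript is $\varepsilon$-private in each $x_i$. There $q_i$ is the probability that subject $i$ sends his or her messages in $z$. Public randomness is part of the transcript, and an estimator is a function of the transcript.

At a given $P\in\mathcal P$ we assume the following.

**Condition C1.** There are a linear space $\mathcal T\subset L^1_0(P)$ and a linear map $\dot\theta:\mathcal T\to\mathbb R^d$ with this property. For each $s=(s_1,\dots,s_d)\in\mathcal T^d$ there is a submodel $\{P_t\}\subset\mathcal P$, indexed by a neighborhood of $0\in\mathbb R^d$, with $P_0=P$. The maps $t\mapsto P_t$ (in total variation) and $t\mapsto\theta(P_t)$ are continuously differentiable, and their $j$th partial derivatives at $0$ are $s_jP$ and $\dot\theta(s_j)$.

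A *gradient* is a measurable $\psi:\mathcal X\to\mathbb R^d$ with $P(\psi s)=\dot\theta(s)$ for all $s\in\mathcal T$. A sequence of protocols and estimators has local asymptotic risk
$$\mathcal R(P)=\sup_{\{P_t\},\,b,\,c}\ \limsup_{n\to\infty}\ \sup_{\|t\|\le c/\sqrt n}\mathbb E_{P_t}\big[\,n\|\hat\theta_n-\theta(P_t)\|^2\wedge b\,\big], \tag{3}$$
where the outer supremum is over the submodels in C1 and over $b,c>0$.

**Example 2.1.** Let $\|\psi\|_\infty\le B$. Draw $j$ uniformly from $\{1,\dots,d\}$, and draw a sign $\sigma$ with $\Pr(\sigma=1)=\frac12+\psi_j(x)/(2c_\varepsilon B)$. Release $Z=d\,c_\varepsilon B\,\sigma e_j$, where $e_j$ is the $j$th unit vector. The sign probabilities lie in $[1/(\kappa+1),\kappa/(\kappa+1)]$, so this is a channel. It satisfies $\mathbb E(Z\mid X=x)=\psi(x)$ and $\|Z\|=dc_\varepsilon B$. We call this standard device the *basic channel* for $\psi$.

**Example 2.2.** Let $\theta$ be the mean on $\mathcal X=\{-1,0,1\}$. The basic channel has variance $c_\varepsilon^2$ whenever $\theta=0$. Alternatively, report the true value with probability $\kappa/(\kappa+2)$ and each other value with probability $1/(\kappa+2)$, and multiply the report by $(\kappa+2)/(\kappa-1)$. This is also unbiased. Its variance is $2(\kappa+2)/(\kappa-1)^2$ at $P=\delta_0$ and $(\kappa+1)(\kappa+2)/(\kappa-1)^2$ at $P=(\delta_{-1}+\delta_1)/2$. For $\kappa=4$ these are $12/9$ and $30/9$, against $25/9$ for the basic channel. The two laws have the same mean, so the parameter does not determine which channel is better.

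## 3. The private efficiency bound

A channel with output $Z\in\mathbb R^d$ is *unbiased for* $\psi$ if $\mathbb E(Z\mid X=x)=\psi(x)$ for every $x$. For bounded $\psi$ define
$$v_P(\psi)=\inf\big\{\mathbb E_P\|Z-P\psi\|^2:\ Z\text{ unbiased for }\psi\big\},$$
and set
$$V(P)=\inf\{v_P(\psi):\ \psi\text{ a bounded gradient}\},\qquad \inf\emptyset=\infty.$$
For $s\in L_0^1(P)^d$ define
$$\|s\|_\varepsilon^2=\sup_Q\ \mathbb E_P\big\|\mathbb E_P\{s(X)\mid Z\}\big\|^2,$$
where $Q$ ranges over all channels and $Z$ is the output. This is a supremum of squared seminorms, and $\|s\|_\varepsilon\le\kappa P\|s\|$ by (1).

We call $\psi$ *full* for $P$ if all its values lie in the support of the law of $\psi(X)$. Every bounded function becomes full after a change on a $P$-null set.

**Theorem 3.1.** *Under C1,*
$$V(P)=\sup_{s\in\mathcal T^d,\ s\neq0}\frac{\big\{\sum_{j=1}^d\dot\theta_j(s_j)\big\}^2}{\|s\|_\varepsilon^2}. \tag{4}$$
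*This quantity is finite if and only if there is a bounded gradient, and then the infimum over gradients is attained. If $\mathcal T$ is dense in $L^1_0(P)$, then $V(P)=v_P(\psi)$ for every full bounded gradient $\psi$.*

*Proof.* See Appendix A.2.

**Theorem 3.2.** *Under C1, every sequence of protocols and estimators satisfies $\mathcal R(P)\ge V(P)$. This remains true with $\liminf$ in place of $\limsup$ in (3).*

*Proof.* See Appendix A.3.

We therefore call a procedure *efficient at $P$* if $\mathcal R(P)=V(P)$. Some comments are in order.

- Replacing $\|s\|_\varepsilon$ by the $L^2(P)$ norm in (4) gives the trace of the classical bound. Since $\|\cdot\|_\varepsilon$ is not a Hilbert norm in general, the best gradient need not be the canonical one. For a normal mean the canonical gradient is unbounded and cannot be used.
- Equality (4) exchanges the order of two choices. The statistician loses nothing by fixing the channel before the least favorable submodel is revealed.
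- Weighted quadratic losses are covered by replacing $\theta$ with $W\theta$ for a matrix $W$.

**Example 3.1.** Let $\mathcal P$ consist of the laws on $\mathbb R$ with a continuous positive density $f$, and let $\theta$ be the $\alpha$-quantile. Take $\mathcal T$ to be the bounded continuous functions of mean zero, with $P_t=(1+ts)P$. Then C1 holds, $\mathcal T$ is dense, and $\psi(x)=(\alpha-\mathbb 1\{x\le\theta\})/f(\theta)$ is a full gradient.

By Lemma A.1(c), it suffices to consider channels that depend only on the indicator. Every channel with a binary input is a post-processing of randomized response [14]. By the Rao–Blackwell theorem, debiased randomized response is therefore optimal, and
$$V(P)=\frac1{f(\theta)^2}\Big\{\alpha(1-\alpha)+\frac{\kappa}{(\kappa-1)^2}\Big\}.$$
This is the asymptotic variance of the stochastic approximation estimator in [17].

## 4. The NP-APD procedure

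The optimal channel depends on $P$ through the law of $\psi(X)$. The NP-APD estimates this law privately and then applies the corresponding channel. Let $m=\lceil\sqrt n\rceil$, $L=\lceil m^{1/(3d+2)}\rceil$ and $N=n-n_0-m$, with $N\ge1$. Each step uses new subjects.

1. **Pilot.** A protocol on $n_0$ subjects, with finitely many possible transcripts, returns a vector $\tilde\theta$ and a bounded function $\tilde\psi:\mathcal X\to\mathbb R^d$. Put $B=\|\tilde\psi\|_\infty$. We allow $n_0=0$.

2. **Estimating the distribution.** Split $[-B,B]^d$ into $L^d$ equal cubes. Let $A_1,\dots,A_J$ be their nonempty preimages under $\tilde\psi$. Choose $x_j\in A_j$ and set $\bar\psi=\tilde\psi(x_j)$ on $A_j$, so that $\|\tilde\psi-\bar\psi\|_\infty\le2\sqrt d\,B/L$. Then $m$ subjects release the vector of cell indicators through the basic channel in dimension $J$. Let $\hat p$ be the Euclidean projection of the average output onto the probability simplex.

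3. **Estimating the target.** Consider the channels that depend only on the cell and are unbiased for $\bar\psi$. Choose one, $\hat Q$, whose second moment under $\hat p$ is within $B^2/L$ of the infimum.

4. **Implementing the target.** Each of the last $N$ subjects randomizes between two channels. With probability $1-1/L$ the subject releases the output of $\hat Q$ divided by $1-1/L$. With probability $1/L$ the subject releases $L$ times the output of the basic channel for $\tilde\psi-\bar\psi$. The estimator $\hat\theta_n$ is $\tilde\theta$ plus the average of these $N$ outputs.

Each subject uses one channel once, so this is a protocol. The choices in steps 2 and 3 depend on finitely many transcripts and are thus measurable. The second channel in step 4 removes the discretization bias exactly. As a result, the grid can be refined slowly and errors in $\hat p$ affect only the variance.

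## 5. Asymptotic properties of the NP-APD

Let $\mathcal F_0$ be the σ-field generated by the pilot.

**Theorem 5.1.** *There is a constant $K$, depending only on $d$ and $\varepsilon$, such that for every $P\in\mathcal P$ the NP-APD satisfies $\mathbb E_P(\hat\theta_n\mid\mathcal F_0)=\tilde\theta+P\tilde\psi$ and*
$$\mathbb E_P\big(\|\hat\theta_n-\theta(P)\|^2\mid\mathcal F_0\big)\le\|\tilde\theta+P\tilde\psi-\theta(P)\|^2+\frac{v_P(\tilde\psi)+K\|\tilde\psi\|_\infty^2\,n^{-1/(6d+4)}}{N}. \tag{5}$$

*Proof.* See Appendix A.4.

For linear functionals no pilot is needed, and the design has two rounds.

**Theorem 5.2.** *Let $\mathcal P$ contain all laws on $\mathcal X$, and let $\theta(P)=Pg$ with $g:\mathcal X\to\mathbb R^d$ bounded. The NP-APD with $n_0=0$, $\tilde\theta=0$ and $\tilde\psi=g$ is unbiased, and*
$$\limsup_{n\to\infty}\ \sup_{P\in\mathcal P}\big\{n\,\mathbb E_P\|\hat\theta_n-Pg\|^2-v_P(g)\big\}\le0 .$$
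*Conversely, for every $P$, every $\delta>0$ and every sequence of protocols and estimators,*
$$\liminf_{n\to\infty}\ \sup_{\|P'-P\|_1\le\delta}n\,\mathbb E_{P'}\|\hat\theta_n-P'g\|^2\ge v_P(g).$$
*In particular, $n$ times the minimax risk converges to $\sup_Pv_P(g)$.*

*Proof.* See Appendix A.5.

For nonlinear functionals some assumption on the pilot is to be expected. Even without privacy, a finite information bound need not be attainable [18]. We use a private version of the usual no-bias condition [16].

**Condition C2.** $n_0=o(n)$. For every submodel in C1 and every $t_n=O(n^{-1/2})$, under $P_n=P_{t_n}$,
$$\|\tilde\psi\|_\infty=O_p(1),\qquad v_P(\tilde\psi)\le V(P)+o_p(1),\qquad \tilde\theta+P_n\tilde\psi-\theta(P_n)=o_p(n^{-1/2}).$$

By Lemma A.1(a), the first two requirements hold if $\tilde\psi$ converges uniformly in probability to an optimal gradient.

**Theorem 5.3.** *Under C1 and C2, the NP-APD is efficient at $P$.*

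*Proof.* See Appendix A.5.

### 5.1. Examples

**Example 5.1.** Let $\mathcal X$ be the unit ball of $\mathbb R^d$ and $g(x)=x$. Let $U$ be uniform on the unit sphere, and let $\gamma\in(0,1)$ be the unique solution of
$$\gamma=(\kappa-1)\,\mathbb E(U_1-\gamma)_+ .$$
We show that $n$ times the minimax risk converges to $\gamma^{-2}$.

For the lower bound, take $P$ uniform on the sphere and $s(x)=x$. The numerator in (4) is then $1$. For any function $u$ with values in $[1,\kappa]$ and any unit vector $e$,
$$P\{u(x)(e^\top x-\gamma)\}\le-\gamma+(\kappa-1)\mathbb E(U_1-\gamma)_+=0 .$$
Hence $\|\mathbb E(X\mid Z)\|\le\gamma$ for every channel. So $\|s\|_\varepsilon\le\gamma$, and Theorem 3.2 gives the lower bound $\gamma^{-2}$.

For the upper bound, use the PrivUnit channel [5]. Round $x$ without bias to a point $y$ of the sphere. Draw $z$ on the sphere with density proportional to $1+(\kappa-1)\mathbb 1\{z^\top y>\gamma\}$, and release $z/\gamma$. This weight gives equality in the last display, so by symmetry $\mathbb E(z\mid y)=\gamma y$. The output is thus unbiased and has norm $1/\gamma$.

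The constant is $\coth^2(\varepsilon/2)$ for $d=1$ and $\coth^2(\varepsilon/4)$ for $d=3$. PrivUnit is optimal among non-interactive unbiased protocols by [2]. For the population mean, it is therefore also asymptotically minimax among biased and fully interactive ones.

**Example 5.2.** Let $\mathcal X=\{1,\dots,k\}$ and $g(x)=e_x$. Take $P$ uniform and $s(x)=e_x-k^{-1}\mathbf 1$, so the numerator in (4) is $(1-1/k)^2$. Under any channel, the posterior vector lies in the polytope spanned by the normalized vectors of $\{1,\kappa\}^k$. By convexity,
$$\|s\|_\varepsilon^2\le\max_{0<j<k}\frac{(\kappa-1)^2j(k-j)}{k(j\kappa+k-j)^2}.$$
The minimax constant is therefore at least
$$\frac{(k-1)^2}{k(\kappa-1)^2}\ \min_{0<j<k}\frac{(j\kappa+k-j)^2}{j(k-j)} .$$
This is the constant attained non-interactively by Ye and Barg [23], so interaction does not lower it.

**Example 5.3.** Let $\mathcal X$ be a compact metric space and $\Theta\subset\mathbb R^d$ a compact convex set. Let $u_\vartheta(x)\in\mathbb R^d$ be continuous in $x$ and twice differentiable in $\vartheta$, with $u$ and both derivatives uniformly bounded. Let $\mathcal P$ consist of the laws with full support for which $Pu_\vartheta=0$ has a unique root $\theta(P)$ in $\Theta$, this root is interior, and $A=P\nabla u_{\theta(P)}$ is invertible. Logistic regression with bounded covariates, possibly misspecified, is an instance.

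By the implicit function theorem, C1 holds with all bounded scores and $P_t=(1+t^\top s)P$. The gradient $\psi=-A^{-1}u_{\theta(P)}$ is full, so $V(P)=v_P(\psi)$.

To verify C2, use batches of $\lceil n^{2/3}\rceil$ subjects and the basic channel.

- The first batch releases $u_\vartheta(X)$ jointly over a grid of mesh $n^{-1/(9d)}$. There are $O(n^{1/9})$ grid points, so the outputs have norm $O(n^{1/6})$ and their average has error $O_p(n^{-1/6})$. Since $\|Pu_\vartheta\|\ge c\|\vartheta-\theta(P)\|$ on $\Theta$ for some $c>0$, the grid point with the smallest estimated norm has error $O_p(n^{-1/(9d)})$.
- Each further batch releases $(u_\vartheta,\nabla u_\vartheta)$ at the current point. A Newton step, projected onto $\Theta$, turns an error $e$ into $O_p(e^2+n^{-1/3})$. A fixed number of steps gives $\tilde\theta$ with error $O_p(n^{-1/3})$.
- A last batch gives $\tilde A$ with error $O_p(n^{-1/3})$.

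Set $\tilde\psi=-\tilde A^{-1}u_{\tilde\theta}$, using pseudo-inverses when needed. Then $\|\tilde\psi-\psi\|_\infty=o_p(1)$, and Taylor's formula gives $\tilde\theta+P_n\tilde\psi-\theta(P_n)=O_p(n^{-2/3})$. Hence the NP-APD is efficient at every $P\in\mathcal P$.

## 6. Parametric models of any dimension

In a parametric model the pilot estimates $P$ in total variation, so the histogram step can be dropped.

**Condition C3.** $\mathcal P=\{P_\eta:\eta\in H\}$ with $H\subset\mathbb R^p$ open. The map $\eta\mapsto P_\eta$ is one-to-one and continuously differentiable in total variation, with linearly independent partial derivatives. The map $\eta\mapsto\theta(P_\eta)$ is continuously differentiable, with Jacobian $D_\eta$.

The assumptions on the model hold for every identifiable regular parametric model in the sense of [6]. The derivative $\dot P_\eta$ vanishes on $P_\eta$-null sets, because the probability of such a set is minimized at $\eta$. Thus $\dot P_\eta=\dot\ell_\eta P_\eta$ for a score vector $\dot\ell_\eta$, and C1 holds with the submodels $P_{\eta+At}$, where $A\in\mathbb R^{p\times d}$.

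**Theorem 6.1.** *Under C3, the bound*
$$V(P_\eta)=\max_{A\ne0}\frac{\{\operatorname{tr}(D_\eta A)\}^2}{\|A^\top\dot\ell_\eta\|_\varepsilon^2}$$
*is finite and continuous in $\eta$. There is a two-round procedure such that, for all $b>0$ and all $\eta_n\to\eta\in H$,*
$$\limsup_{n\to\infty}\mathbb E_{P_{\eta_n}}\big[n\|\hat\theta_n-\theta(P_{\eta_n})\|^2\wedge b\big]\le V(P_\eta).$$
*In particular, this procedure is efficient at every $\eta$.*

*Proof.* See Appendix A.6.

For $p=d=1$ and $\theta=\eta$, the bound is the reciprocal of the largest private Fisher information, as in [20].

## 7. The need for adaptation

A protocol is *non-interactive* if each subject reports once, through a channel that may depend on the subject's index and on public randomness but not on other reports. Such protocols achieve the worst-case constants in Examples 5.1 and 5.2. They cannot in general be efficient at all distributions.

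**Theorem 7.1.** *Let $\theta$ be the mean on $\{-1,0,1\}$, with $\mathcal P$ unrestricted, and let $\varepsilon>\log2$. No sequence of non-interactive protocols and estimators is efficient at every $P$ with full support.*

*Proof.* See Appendix A.7.

By Theorem 5.2, two rounds are therefore both necessary and sufficient in this problem.

## 8. Discussion

Efficiency under LDP has the same structure as in the classical theory, with the variance of an influence function replaced by the least variance of a private unbiased release of it. The lower bound needs only C1. It is attained with no further assumption for bounded linear functionals, smooth estimating equations and regular parametric models. In those problems, querying subjects repeatedly brings no first-order gain.

Some limitations remain. For other semiparametric models, attainment is conditional on C2, which must be checked case by case. The results concern quadratic loss and pure LDP, with $d$ and $\varepsilon$ fixed. The remainder in (5) has not been optimized, and we make no claim about finite-sample performance or the cost of computing $\hat Q$. Growing dimension, approximate privacy and second-order terms are natural next questions.

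## Appendix A. Proofs of the main results

### A.1. Two lemmas

For bounded $\psi$, let $w_P(\psi)$ be the infimum of $(\mathbb E_P\|Z\|^2)^{1/2}$ over channels unbiased for $\psi$. Then $v_P(\psi)=w_P(\psi)^2-\|P\psi\|^2$.

**Lemma A.1.**

*(a) $w_P$ is a seminorm, and $w_P(\psi)\le dc_\varepsilon\|\psi\|_\infty$.*

*(b) For every channel, $\mathbb E_{P'}\|Z\|^2\le(1+\kappa\|P'-P\|_1)\,\mathbb E_P\|Z\|^2$. Consequently $|v_{P'}(\psi)-v_P(\psi)|\le K\|\psi\|^2_\infty\|P'-P\|_1$, with $K$ depending only on $d$ and $\varepsilon$.*

*(c) If $\psi$ is constant on the cells of a finite partition, the infimum defining $w_P(\psi)$ may be restricted to channels that depend only on the cell. For these channels, (b) holds with the $\ell_1$ distance between the cell probabilities.*

*Proof.* (a) Homogeneity is clear, and the bound follows from Example 2.1. Let $Z_1,Z_2$ be unbiased for $\psi_1,\psi_2$, with second moments $m_1,m_2$. Release $Z_1/a$ with probability $a$, and $Z_2/(1-a)$ otherwise. This is unbiased for $\psi_1+\psi_2$, with second moment $m_1/a+m_2/(1-a)$. The infimum over $a\in(0,1)$ is $(\sqrt{m_1}+\sqrt{m_2})^2$.

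(b) Apply (1) to $u(x)=\mathbb E(\|Z\|^2\mid X=x)$ and $\nu=P'-P$. The second statement then follows from (a).

(c) On each cell, replace $Q(\cdot\mid x)$ by its average under the conditional law of $X$ given that cell. On a null cell, use any one of its points. The result is a channel, unbiased for $\psi$, with the same second moment. Now apply (b) on the finite set of cells. ∎

**Lemma A.2.** *For bounded $\psi$ and $s\in L_0^1(P)^d$, we have $|P(\psi^\top s)|\le v_P(\psi)^{1/2}\|s\|_\varepsilon$. In particular, $\|\cdot\|_\varepsilon$ is a norm. If $\psi$ is full, then*
$$v_P(\psi)^{1/2}=\sup\{P(\psi^\top s):\|s\|_\varepsilon\le1\}.$$

*Proof.* Adding a constant to $\psi$ changes neither side, so assume $P\psi=0$. If $Z$ is unbiased for $\psi$ and square integrable, then
$$P(\psi^\top s)=\mathbb E\{Z^\top s(X)\}=\mathbb E\big[Z^\top\mathbb E\{s(X)\mid Z\}\big].$$
The inequality follows from Cauchy–Schwarz. If $s\ne0$, some bounded $\psi$ has $P(\psi^\top s)\neq0$, so $\|s\|_\varepsilon>0$.

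Now let $\psi$ be full, and call the supremum $M$. Choose a finite $\delta$-net in the support of the law of $\psi(X)$. Partition $\mathcal X$ according to the net point nearest to $\psi(x)$. Every cell has positive probability, since it contains the preimage of a ball around a support point. Let $\bar\psi$ be the conditional expectation of $\psi$ given the cell. Fullness gives $\|\psi-\bar\psi\|_\infty\le2\delta$.

Let $\mathcal H$ be the finite-dimensional space of centered $\mathbb R^d$-valued functions that are constant on cells. By the Hahn–Banach theorem, there is $s\in\mathcal H$ with
$$P(\bar\psi^\top s)=w_P(\bar\psi),\qquad P(\varphi^\top s)\le w_P(\varphi)\quad\text{for all }\varphi\in\mathcal H.$$

We claim that $\|s\|_\varepsilon\le1$. Take any channel and average it within cells. This does not change the joint law of $s(X)$ and the output. Let $Z$ be the conditional expectation of $s(X)$ given the output, and put $\varphi(x)=\mathbb E(Z\mid X=x)$. Then $\varphi\in\mathcal H$, and $Z$ is the output of a channel unbiased for $\varphi$. Hence
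$$\mathbb E\|Z\|^2=\mathbb E\{Z^\top s(X)\}=P(\varphi^\top s)\le w_P(\varphi)\le(\mathbb E\|Z\|^2)^{1/2},$$
which proves the claim.

It follows that $w_P(\bar\psi)=P(\bar\psi^\top s)=P(\psi^\top s)\le M$. By Lemma A.1(a), $w_P(\psi)\le M+2dc_\varepsilon\delta$. Let $\delta\to0$. ∎

### A.2. Proof of Theorem 3.1

Put $\Lambda(s)=\sum_j\dot\theta_j(s_j)$, and let $M^2$ be the right side of (4). If $\psi$ is a bounded gradient, then $\Lambda(s)=P(\psi^\top s)$ on $\mathcal T^d$. Lemma A.2 gives $M^2\le v_P(\psi)<\infty$. Thus $M^2\le V(P)$.

Suppose that $M<\infty$. By the Hahn–Banach theorem, $\Lambda$ extends linearly to $L_0^1(P)^d$ with
$$|\Lambda(s)|\le M\|s\|_\varepsilon\le M\kappa P\|s\|.$$
Therefore $\Lambda(s)=P(\psi^\top s)$ for some bounded $\psi$, which we may take to be full. Vectors $s\in\mathcal T^d$ with a single nonzero coordinate show that $\psi$ is a gradient. Lemma A.2 gives $v_P(\psi)\le M^2$. This proves (4), the finiteness criterion and attainment.

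If $\mathcal T$ is dense, the supremum in Lemma A.2 may be restricted to $\mathcal T^d$, because $\|\cdot\|_\varepsilon$ is continuous in $L^1(P)$. This gives the last assertion. ∎

### A.3. Proof of Theorem 3.2

For a channel $Q$ with density $q$ with respect to $\lambda$, a law $P$ and a vector measure $\nu$, put
$$I_Q(P,\nu)=\int\frac{\|\int q(z,x)\,\nu(dx)\|^2}{\int q(z,x)\,P(dx)}\,\lambda(dz),\qquad I(P,\nu)=\sup_QI_Q(P,\nu).$$
Thus $I(P,sP)=\|s\|_\varepsilon^2$. By (1),
$$\textstyle\int q\,dP\le(1+\kappa\|P-P'\|_1)\int q\,dP',\qquad \|\int q\,d(\nu'-\nu)\|\le\kappa\|\nu'-\nu\|_1\int q\,dP.$$
Minkowski's inequality then gives
$$I_Q(P',\nu')^{1/2}\le(1+\kappa\|P-P'\|_1)^{1/2}\big\{I_Q(P,\nu)^{1/2}+\kappa\|\nu'-\nu\|_1\big\}. \tag{6}$$
In particular, $I$ is jointly continuous in total variation.

*Information in the transcript.* Fix $s\in\mathcal T^d$ and its submodel. Write $\dot P_t$ for the derivative of $P_t$, and $\theta_t=\theta(P_t)$. In (2), discard the transcripts at which some $q_i$ vanishes identically, and set $a_i(z,t)=\int q_i(z,x)P_t(dx)$. Each $a_i$ is positive and continuously differentiable in $t$, with $\|\nabla a_i\|\le\kappa\|\dot P_t\|_1a_i$. The transcript has density $f_t=\prod_ia_i$ and bounded score $S_t=\sum_i\nabla a_i/a_i$.

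The product (2) integrates to one for all data, and $\dot P_t(\mathcal X)=0$. By Fubini's theorem, $\mathbb E_tS_t=0$ and, for $i\ne j$,
$$\mathbb E_t\frac{\nabla a_i^\top\nabla a_j}{a_ia_j}=\int\nabla a_i^\top\nabla a_j\prod_{l\ne i,j}a_l\,d\lambda=\|\dot P_t(\mathcal X)\|^2=0 .$$
The $i$th diagonal term equals $I_Q(P_t,\dot P_t)$ for the channel with density $q_i(z,x)\prod_{l\ne i}a_l(z,t)$. Therefore
$$\mathbb E_t\|S_t\|^2\le n\,I(P_t,\dot P_t). \tag{7}$$

*The van Trees argument.* Fix $c>0$. For some $r$ and all large $n$, the points $\theta_t$ with $\|t\|\le c/\sqrt n$ lie in the ball of radius $r/\sqrt n$ around $\theta_0$. Let $T$ be the projection of $\hat\theta_n$ onto this ball. With $b=4r^2$, for these $t$,
$$n\|T-\theta_t\|^2\le n\|\hat\theta_n-\theta_t\|^2\wedge b .$$

Take a continuously differentiable density on $\mathbb R^d$, supported in the unit ball, whose Fisher information has finite trace $I_0$. Let $\pi$ be its rescaling to the ball of radius $c/\sqrt n$. Integration by parts in $t$ gives
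$$\iint(T-\theta_t)^\top\nabla_t(f_t\pi)\,dt\,d\lambda=\int\operatorname{div}\theta_t\;\pi(t)\,dt .$$
By Cauchy–Schwarz, (7) and $\mathbb E_tS_t=0$,
$$\int n\,\mathbb E_t\|T-\theta_t\|^2\pi(t)\,dt\ge\frac{\big(\int\operatorname{div}\theta_t\;\pi(t)\,dt\big)^2}{\int I(P_t,\dot P_t)\pi(t)\,dt+I_0/c^2}.$$
By C1 and (6), the right side converges to $\Lambda(s)^2/(\|s\|_\varepsilon^2+I_0/c^2)$. Take the supremum over $c$ and $s$, and apply Theorem 3.1. ∎

### A.4. Proof of Theorem 5.1

Condition on $\mathcal F_0$. Below, $K_1,K_2,\dots$ depend only on $d$ and $\varepsilon$. Let $p$ be the vector of true cell probabilities and $D=\|\hat p-p\|_1\le2$. The outputs in step 2 have norm $Jc_\varepsilon$, and projection onto the simplex does not increase the Euclidean distance to $p$. Hence
$$\mathbb E(D\mid\mathcal F_0)\le c_\varepsilon J^{3/2}m^{-1/2}\le c_\varepsilon L^{3d/2}m^{-1/2}.$$

Let $S$ be the second moment of the output of $\hat Q$ under $P$. Apply Lemma A.1(c) twice, first from $p$ to $\hat p$ and then back. This gives
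$$S\le(1+\kappa D)\big\{(1+\kappa D)\,w_P(\bar\psi)^2+B^2/L\big\}.$$
By Lemma A.1(a), $w_P(\bar\psi)\le w_P(\tilde\psi)+K_1B/L$ and $w_P(\tilde\psi)\le dc_\varepsilon B$.

Given steps 1 to 3, the outputs of step 4 are i.i.d. with mean $P\bar\psi+P(\tilde\psi-\bar\psi)=P\tilde\psi$. Since $L\ge2$, their second moment is at most
$$\frac S{1-1/L}+L\Big(dc_\varepsilon\frac{2\sqrt d\,B}L\Big)^2\le w_P(\tilde\psi)^2+K_2B^2(D+1/L).$$
Subtracting $\|P\tilde\psi\|^2$ bounds their total variance by $v_P(\tilde\psi)+K_2B^2(D+1/L)$. Finally,
$$1/L+L^{3d/2}m^{-1/2}\le K_3\,n^{-1/(6d+4)}.$$
The bias–variance decomposition now gives (5). ∎

### A.5. Proofs of Theorems 5.2 and 5.3

The upper bound in Theorem 5.2 follows from (5), because the bias is zero, $N/n\to1$, and $v_P(g)$ is bounded uniformly in $P$.

For the lower bound, choose points $x_k$ such that the values $g(x_k)$ are dense in the range of $g$. Put
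$$P^a=(1-a)P+a\sum_{k\ge1}2^{-k}\delta_{x_k},\qquad 0<a<\min(1,\delta/2).$$
Then $g$ is full for $P^a$. Condition C1 holds at $P^a$ with all bounded centered scores and the submodels $(1+t^\top s)P^a$. For large $n$, the parts of these submodels used in (3) lie within distance $\delta$ of $P$. Theorems 3.1 and 3.2 bound the limit inferior from below by $v_{P^a}(g)$. As $a\to0$, this tends to $v_P(g)$ by Lemma A.1(b). Combining the two bounds gives the minimax statement.

For Theorem 5.3, let $P_n$ be as in C2. Inequality (5) and Lemma A.1(b) give
$$n\,\mathbb E_{P_n}\big(\|\hat\theta_n-\theta(P_n)\|^2\mid\mathcal F_0\big)\le V(P)+o_p(1).$$
The function $y\mapsto y\wedge b$ is concave and bounded. Jensen's inequality and bounded convergence therefore give $\mathcal R(P)\le V(P)$. Theorem 3.2 gives the reverse inequality. ∎

### A.6. Proof of Theorem 6.1

Write $V(\eta)=V(P_\eta)$ and $\theta(\eta)=\theta(P_\eta)$. The formula is (4). Its denominator is $I(P_\eta,A^\top\dot P_\eta)$, which is continuous in $(\eta,A)$ by (6). It is positive for $A\ne0$, by Lemma A.2 and linear independence. Restricting $A$ to the unit sphere shows that $V$ is finite and continuous.

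*A pilot on a compact set.* Fix a compact $H'\subset H$. We first find a bounded vector function $g$ and $c>0$ such that
$$\|P_\eta g-P_{\eta'}g\|\ge c\|\eta-\eta'\|\qquad\text{for all }\eta,\eta'\in H'. \tag{8}$$
At each $\eta_0\in H'$, linear independence gives a bounded $\varphi$ such that $\eta\mapsto P_\eta\varphi$ has the identity as its Jacobian at $\eta_0$. On a ball around $\eta_0$, this map satisfies (8) with $c=1/2$. Finitely many such balls cover $H'$. Their functions handle all pairs at distance less than a Lebesgue number of the cover.

The remaining pairs form a compact set. By injectivity and continuity, each of them has a neighborhood on which one indicator function separates $P_\eta$ from $P_{\eta'}$ by a fixed positive amount. Take a finite subcover and stack all the chosen functions into $g$. This proves (8).

Fix $a\in(0,1)$. In the first round, $\lceil an\rceil$ subjects release $g$ through the basic channel. Let $\tilde\eta$ minimize over $H'$ the distance between $P_\eta g$ and the average output. By (8), $\tilde\eta-\eta=O_p(n^{-1/2})$ uniformly in $\eta\in H'$.

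*The second round.* Choose a gradient $\tilde\psi$ at $P_{\tilde\eta}$ with $P_{\tilde\eta}\tilde\psi=0$, and a channel unbiased for it whose second moment under $P_{\tilde\eta}$ is at most $V(\tilde\eta)+1/n$. Jensen's inequality and privacy give $\|\tilde\psi\|^2_\infty\le\kappa\{\max_{H'}V+1\}$. The remaining subjects use this channel, and $\hat\theta_n$ is $\theta(\tilde\eta)$ plus their average output.

Since $\tilde\psi$ is a centered gradient, the conditional bias equals
$$\big\{P_\eta-P_{\tilde\eta}-(\eta-\tilde\eta)^\top\dot P_{\tilde\eta}\big\}\tilde\psi-\big\{\theta(\eta)-\theta(\tilde\eta)-D_{\tilde\eta}(\eta-\tilde\eta)\big\}.$$
The derivatives are uniformly continuous on a compact neighborhood of $H'$, so this is $o_p(n^{-1/2})$ uniformly on $H'$. By Lemma A.1(b) and the continuity of $V$, $n$ times the conditional total variance is at most $V(\eta)/(1-a)+o_p(1)$, again uniformly. As in Appendix A.5, for every $b$,
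$$\limsup_{n\to\infty}\ \sup_{\eta\in H'}\Big\{\mathbb E_{P_\eta}\big[n\|\hat\theta_n-\theta(\eta)\|^2\wedge b\big]-\frac{V(\eta)}{1-a}\Big\}\le0 .$$

*Removing $H'$ and $a$.* Let $H_1\subset H_2\subset\cdots$ be compact sets whose interiors cover $H$. Apply the construction with $H'=H_j$, $b=j$ and $a$ small enough. We obtain a procedure whose truncated risk is at most $V(\eta)+1/j$ on $H_j$ for all $n\ge n_j$, where we may take $n_j$ strictly increasing. Use the $j$th procedure when $n_j\le n<n_{j+1}$. The claim follows from the continuity of $V$. ∎

### A.7. Proof of Theorem 7.1

Let $g(x)=x$ and $\nu=(\delta_1-\delta_{-1})/2$. Along $P+t\nu$ the mean has derivative $1$. For a non-interactive protocol, the Fisher information of the transcript along this path is $nI_{Q_n}(P+t\nu,\nu)$. Here $Q_n$ picks a subject uniformly and reports the index, the public randomness and that subject's output.

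Let $q=(q_{-1},q_0,q_1)$ be the densities of the three output laws of $Q_n$ with respect to their average. Let $\mu_n$ be the law of $q$ under that average. It is supported on the compact set
$$\{q:\ q_{-1}+q_0+q_1=3,\ \ 0\le q_x\le\kappa q_{x'}\ \text{for all }x,x'\},$$
and $\int q_x\,d\mu_n=1$ for each $x$. Along a subsequence, $\mu_n$ converges weakly to some $\mu$. Along it, for every $P$,
$$I_{Q_n}(P,\nu)\to I_\mu(P):=\int\frac{(q_1-q_{-1})^2}{4\sum_xP(\{x\})q_x}\,d\mu .$$
The argument of Appendix A.3, with (6) applied to $Q_n$, gives $\mathcal R(P)\ge1/I_\mu(P)$ at each $P$ with full support. At such $P$ we have $V(P)=v_P(g)$. Efficiency at all of them would imply, by continuity,
$$I_\mu(P)\,v_P(g)\ge1\qquad\text{for every }P. \tag{9}$$

Take $P=(\delta_{-1}+\delta_1)/2$. Example 2.2 gives $v_P(g)\le c_\varepsilon^2$, while privacy gives
$$I_\mu(P)=\int\Big(\frac{q_1-q_{-1}}{q_1+q_{-1}}\Big)^2\frac{q_1+q_{-1}}2\,d\mu\le c_\varepsilon^{-2}.$$
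So (9) forces equality. Writing $\ell=\min(q_1,q_{-1})$, this means that $\max(q_1,q_{-1})=\kappa\ell$ $\mu$-almost everywhere. It follows that $\int\ell\,d\mu=2/(\kappa+1)$ and $\ell\le q_0\le\kappa\ell$.

The inequality $(q_0-\ell)(\kappa\ell-q_0)\ge0$ is equivalent to $\ell^2/q_0\le\{(\kappa+1)\ell-q_0\}/\kappa$. Therefore
$$I_\mu(\delta_0)=\frac{(\kappa-1)^2}4\int\frac{\ell^2}{q_0}\,d\mu\le\frac{(\kappa-1)^2}{4\kappa}.$$
Example 2.2 also gives $v_{\delta_0}(g)\le2(\kappa+2)/(\kappa-1)^2$. The product of these two bounds is $(\kappa+2)/(2\kappa)$, which is less than $1$ when $\kappa>2$. This contradicts (9). ∎
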